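# Semidefinite tests of mixed unitarity have two thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bäcker, Beyer and Strunz recently used quantum memory to construct a hierarchy of semidefinite programs that detects unital channels without a mixed-unitary decomposition. We determine the worst-case power of this hierarchy in large dimension $d$. Our figure of merit is the lowest classical-memory recovery fidelity of a channel that level $k$ fails to detect. For $k=\lceil d^\gamma\rceil$ it tends to $1/2$ if $\gamma<1$, to $64/(9\pi^2)\approx0.72$ if $1<\gamma<2$, and to $1$ if $\gamma>2$. No other semidefinite relaxation has smaller thresholds, up to logarithmic factors in the exponent of its size. In particular, approximating the mixed-unitary channels to a small constant error in diamond norm requires programs of size $\exp(\Omega(d^2/\log^2d))$, while level $O(d^2)$ suffices. All results are unconditional.

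## I. Introduction

A quantum system driven by classical noise evolves under a mixed-unitary (MU) channel,
$$\mathcal E[\rho]=\sum_ip_iU_i\rho U_i^\dagger ,\tag{1}$$
with probabilities $p_i$ and unitaries $U_i$. Such channels are unital, but in dimension $d\ge3$ there are other unital channels [1,2]. The difference is operational: measuring the environment and applying feedback can undo a channel exactly when it is MU [3]. Deciding this property is NP-hard [4].

Bäcker, Beyer and Strunz [5] observed that $\mathcal E$ is MU precisely when the two-step dynamics $(\mathcal E,\mathrm{id})$ needs no quantum memory. This gives a hierarchy of semidefinite programs (SDPs), whose first level performs well on examples with $d=3,4$. They give no bound on what a finite level can miss.

Several neighboring results bear on this question. Convergence rates are known for separability and for sums of squares on the sphere [6,7]. They give sufficient levels, but not necessary ones. For maximizing a positive quadratic form over unitaries, it is NP-hard to beat the ratio $1/2$ [8]. The constant $64/(9\pi^2)$ is the limiting ratio of the basic SDP for a special block form of that problem [9]. Size lower bounds for arbitrary SDPs, initiated in Ref. [10], have recently become exponential or nearly so for combinatorial problems [11,12]. A direct encoding of such a problem in diagonal unitaries, however, has only $d$ variables.

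In this article we find the worst-case guarantee of the hierarchy at all levels outside two polylogarithmic windows. The guarantee improves twice, near $k=d$ and near $k=d^2$, and is asymptotically constant in between. We then show that every SDP relaxation meets the same two barriers.

## II. Mapping to a moment problem

We write $\tau=\operatorname{tr}/d$, $|K|=(K^\dagger K)^{1/2}$ and $|K\rangle\!\rangle=(\mathbb 1\otimes K)|\Phi^+\rangle$, where $|\Phi^+\rangle=\sum_j|jj\rangle$. A channel with Kraus operators $K_i$ has Choi matrix $E=\sum_i|K_i\rangle\!\rangle\langle\!\langle K_i|$. Positive constants $c,C$ may change from line to line.

The highest entanglement fidelity that can be recovered from $\mathcal E$ with classical memory is [3]
$$F(\mathcal E)=\max\sum_i\tau(|K_i|)^2,\tag{2}$$
where the maximum is over Kraus decompositions. It equals one if and only if $\mathcal E$ is MU. We use two consequences of Eq. (2).

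- **(F1)** If a random matrix $K$ satisfies $\mathbb E|K\rangle\!\rangle\langle\!\langle K|\preceq E$, then $F\ge(\mathbb E\,\tau|K|)^2$. Indeed, by Carathéodory's theorem we may assume that $K$ takes finitely many values. After weighting, these extend to a Kraus decomposition.
- **(F2)** $F$ is at least the squared Uhlmann fidelity between $E/d$ and the normalized Choi matrix of any channel of the form (1). Indeed, by Uhlmann's theorem the root fidelity equals $\sum_i\sqrt{p_i}\,\tau(U_i^\dagger K_i)$ for suitable $K_i$, and Cauchy–Schwarz applies.

Level $k$ of the hierarchy adds symmetric extensions [13] to the SDP of Ref. [5]. Its variable is an operator $X$ on $AB'(BC')^{\otimes k}$ that is invariant under permutations of the $k$ copies of $BC'$. With $X_1$ denoting the marginal on $AB'BC'$, the program is
$$\begin{aligned}s_k=\max_X\ \ &d^{-2}\langle\Phi^+_{AC'}\Phi^+_{B'B}|X_1|\Phi^+_{AC'}\Phi^+_{B'B}\rangle-1\\ \text{s.t. }\ &\operatorname{tr}_{C'}X_1=E\otimes\mathbb 1_B,\\ &X^{\top_j}\succeq0\quad(0\le j\le k),\end{aligned}\tag{3}$$
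where $\top_j$ transposes $j$ of the copies. The witness of Ref. [5] is $s_1$.

A value $s_k<0$ certifies that $\mathcal E$ is not MU. Otherwise we say that $\mathcal E$ *passes* level $k$. Define
$$f_k(d)=\inf\{F(\mathcal E):\mathcal E\text{ is a unital channel on }\mathbb C^d\text{ that passes level }k\}.$$
Level $k$ detects every unital channel with $F<f_k(d)$, and this is the largest number with that property.

**Theorem 1.** *There is a universal constant $C$ such that, for all $d\ge2$ and $k\ge1$,*
$$f_k(d)\ge\max\left\{\frac12,\ \ \frac{64}{9\pi^2}-C\Big(\frac dk\Big)^{1/6},\ \ 1-\Big(\frac{\pi d(d+1)}{2k}\Big)^2\right\}.\tag{4}$$
*Moreover, as $d\to\infty$ with $k=k(d)$,*
$$f_k(d)\to\begin{cases}1/2&\text{if }k=o(d/\log^3d),\\ 64/(9\pi^2)&\text{if }k/d\to\infty\text{ and }k=o(d^2/\log^3d),\\ 1&\text{if }k/d^2\to\infty.\end{cases}\tag{5}$$

We prove Eq. (4) in Sec. III and the matching upper bounds in Sec. IV. The starting point is that a channel which passes level $k$ behaves like a mixture of unitaries on polynomials of low degree.

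**Lemma 1.** *Suppose that $\mathcal E$ passes level $k$. Consider the functions on $U(d)$ that are polynomials of degree at most $k+1$ in $U$ and at most $k+1$ in $\bar U$. There is a linear functional $\mathcal L$ on these functions, real on real functions, such that*
$$\mathcal L(1)=1,\qquad\mathcal L(|U\rangle\!\rangle\langle\!\langle U|)=E,\qquad\mathcal L(|p|^2)\ge0$$
*for every holomorphic polynomial $p$ of degree at most $k+1$.*

The proof is in App. A.

## III. Guarantees for the SDP witnesses

### A. Arbitrary unital channels

The first bound in Eq. (4) is the known noncommutative Khintchine estimate [14]. Put $K=\sum_ig_iK_i$ with independent standard complex Gaussians $g_i$. Unitality and trace preservation give $\mathbb E\tau|K|^2=1$ and $\mathbb E\tau|K|^4=2$. Hölder's inequality yields $\mathbb E\tau|K|\ge1/\sqrt2$, so $F\ge1/2$ by (F1).

### B. Levels beyond $d$

Above level $d$, conditioning makes the covariance of this Gaussian matrix small. The following lemma, proved in App. B, is a variant of global correlation rounding and stochastic localization [15].

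**Lemma 2.** *If $\mathcal E$ passes level $k$, then $E$ is an average of Choi matrices $|M\rangle\!\rangle\langle\!\langle M|+\Sigma$ of unital channels, with $\Sigma\succeq0$ and $\mathbb E\operatorname{tr}\Sigma^2\le6d^2/k$.*

Conditioning also produces an arbitrary mean $M$, so the singular values need not follow the quarter-circle law. The next lemma, proved in App. C, shows that this law is still the worst case.

**Lemma 3.** *Let $Y=M+\sum_ig_iA_i$ satisfy $\mathbb EYY^\dagger=\mathbb EY^\dagger Y=\mathbb 1$. If the covariance $\sum_i|A_i\rangle\!\rangle\langle\!\langle A_i|$ has operator norm at most $v$, then*
$$\mathbb E\,\tau|Y|\ge\frac8{3\pi}-Cv^{1/4}$$
*with a universal constant $C$.*

We now prove the second bound in Eq. (4). It is trivial for $k\le d$ and follows from the third bound for $k\ge10d^2$. In the remaining range put
$$\kappa=d/k,\qquad v=\kappa^{2/3},\qquad\delta=\kappa^{1/3}.$$

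Given $(M,\Sigma)$ from Lemma 2, let $K$ be the complex Gaussian matrix with mean $M$ whose covariance is the spectral part of $\Sigma$ with eigenvalues at most $v$. The discarded part has trace at most $\operatorname{tr}\Sigma^2/v$. With expectations conditional on $(M,\Sigma)$, set
$$D_1=\mathbb 1-(1-\delta)\mathbb EKK^\dagger,\qquad D_2=\mathbb 1-(1-\delta)\mathbb EK^\dagger K.$$
Then $\delta\mathbb 1\preceq D_i\preceq\mathbb 1$ and $\tau D_1=\tau D_2\le\delta+\operatorname{tr}\Sigma^2/(vd)$.

Let $W$ be a new matrix of independent standard complex Gaussians, and put $Z=D_1^{1/2}WD_2^{1/2}/\sqrt{\operatorname{tr}D_1}$. Then $\mathbb EZZ^\dagger=D_1$ and $\mathbb EZ^\dagger Z=D_2$. The covariance of $Z$ has norm at most $1/(\delta d)\le10v$. Lemma 3 therefore applies to $Y=\sqrt{1-\delta}\,K+Z$, with $11v$ in place of $v$.

Averaging over $(M,\Sigma)$ and using $\mathbb E\tau|Z|\le(\mathbb E\tau D_1)^{1/2}\le\sqrt7\,\kappa^{1/6}$, we obtain
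$$\mathbb E\tau|K|\ge\mathbb E\tau|Y|-\mathbb E\tau|Z|\ge\frac8{3\pi}-C\kappa^{1/6}.$$
Since $\mathbb E|K\rangle\!\rangle\langle\!\langle K|\preceq E$, the claim follows from (F1).

### C. Levels beyond $d^2$

The third bound combines the polynomial kernel method [6,7] with a sine profile known from unitary estimation [16]. Let $\ell=\lfloor2k/(d(d+1))\rfloor$. The bound is trivial if $\ell=0$.

For $z\in\{1,\dots,\ell\}^d$, let $\chi_z$ be the character of $U(d)$ with highest weight $\lambda_i=(d-i)\ell+z_i$. Then
$$Q=\sum_z\chi_z\prod_{i=1}^d\sqrt{\frac2{\ell+1}}\sin\frac{\pi z_i}{\ell+1}$$
is a holomorphic polynomial of degree at most $k$. The weights are strictly decreasing, so Pieri's rule gives $\operatorname{tr}(V)\chi_z(V)=\sum_i\chi_{z+e_i}(V)$. Orthonormality of characters under the Haar measure yields
$$\int|Q|^2dV=1,\qquad\int|Q|^2|\operatorname{tr}V|^2dV=d+d(d-1)\cos^2\frac\pi{\ell+1}.$$

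The channel $\rho\mapsto\int|Q(V)|^2V^\dagger\rho V\,dV$ is covariant. It therefore equals $(1-p)\,\mathrm{id}+p\,\mathcal E_D$, where $\mathcal E_D$ is fully depolarizing. Comparing entanglement fidelities gives
$$p=\frac d{d+1}\sin^2\frac\pi{\ell+1}\le\Big(\frac{\pi d(d+1)}{2k}\Big)^2.$$

By Lemma 1, $\omega(V)=\mathcal L(|Q(V^\dagger U)|^2)$ is a probability density. Invariance of the Haar measure gives
$$\int\omega(V)\,V\rho V^\dagger\,dV=(1-p)\mathcal E[\rho]+p\,\mathcal E_D[\rho].\tag{6}$$
Thus $\mathcal E$ lies within $2p$ of an explicit MU channel in diamond norm. The Choi matrix of that channel dominates $(1-p)E$, so (F2) gives $F\ge1-p$. This proves Eq. (4).

## IV. Channels that escape every small SDP

A set has a *semidefinite lift of size $r$* if it is an affine image of an affine slice of the cone of positive semidefinite $r\times r$ matrices.

**Theorem 2.** *Let $(\nu,\varphi)$ be $(1,1/2)$ or $(2,64/(9\pi^2))$. For every $\varepsilon>0$ there is $c>0$ such that the following holds for large $d$. Let $\mathcal K$ be a set of unital channels that contains all MU channels and has a semidefinite lift of size*
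$$r\le\exp(c\,d^\nu/\log^2d).$$
*Then some $\mathcal E\in\mathcal K$ satisfies $F(\mathcal E)\le\varphi+\varepsilon$ and $\frac12\|\mathcal E-\mathcal E'\|_\diamond\ge1-\varphi-\varepsilon$ for every MU channel $\mathcal E'$.*

The channels that pass level $k$ have a lift of size $(k+1)d^{2(k+1)}=\exp(O(k\log d))$. Theorem 2 and Eq. (4) therefore imply Eq. (5).

The channel in Theorem 2 has most of its Kraus weight in a random subspace of a matrix space $\mathcal V$. This subspace is far from all unitaries, but a small SDP cannot certify that. We describe the two choices of $\mathcal V$ here and complete the proof in Apps. D and E.

Fix $\eta>0$. In each case $\mathcal V$ has complex dimension $N=\Theta(d^\nu)$. Its matrices are supported on a $d'\times d'$ corner, with $d'/d\to1$. It contains $U\oplus0$ for a random unitary $U\in U(d')$, and we put $x=|U\oplus0\rangle\!\rangle/\sqrt{d'}$. For large $d$ we need two properties.

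- **(P1)** The mean of $\tau|K|$ over the sphere $\{K\in\mathcal V:\tau(K^\dagger K)=1\}$ is at most $\sqrt\varphi+\eta$.
- **(P2)** For each fixed $\alpha\in(0,1)$ there is an integer $D=\Theta(N)$, with $D\le\alpha N/2$, such that independent copies $x,x'$ satisfy
$$\mathbb E|\langle x,x'\rangle|^{2j}\le3(j+1)\,j!\Big(\frac{1+\alpha/2}N\Big)^j\qquad(0\le j\le D).$$

### A. Full matrices ($\nu=2$)

Take all $d\times d$ matrices and a Haar unitary $U$. Property (P1) follows from the quarter-circle law, whose mean is $8/(3\pi)$. The moment $\mathbb E|\operatorname{tr}U|^{2j}$ is the dimension of the commutant of $U^{\otimes j}$, which is at most $j!$. This gives (P2).

### B. Clifford blocks ($\nu=1$)

As in Ref. [8], we use anticommuting Hermitian unitaries $\gamma_1,\dots,\gamma_m$ of size $b=2^{m/2}$, with $m$ a large even constant. Let $n=\lfloor d/b\rfloor$ and $d'=nb$. The space $\mathcal V$ consists of direct sums of $n$ blocks $\gamma(z)=\sum_az_a\gamma_a$ with $z\in\mathbb C^m$. Thus $N=nm$.

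The matrix $\gamma(z)^\dagger\gamma(z)$ has eigenvalues $|z|^2\pm(|z|^4-|z^\top z|^2)^{1/2}$ with equal multiplicities. The squared mean singular value of a block is therefore $(|z|^2+|z^\top z|)/2$. For a standard complex Gaussian $z$, we have $\mathbb E|z|^2=m$ and $\mathbb E|z^\top z|\le\sqrt{2m}$. By Cauchy–Schwarz over the blocks and homogeneity, the spherical mean of $(\tau|K|)^2$ is at most $(1+\sqrt{2/m})/2$. This gives (P1).

Let $U$ have independent blocks $e^{i\theta}\gamma_a$, with $\theta$ and $a$ uniform. Then $n\langle x,x'\rangle$ is a sum of $n$ independent variables. Each is a uniform phase with probability $1/m$ and zero otherwise. Writing $[y^j]$ for the coefficient of $y^j$, we have, for $0<w\le1$,
$$\mathbb E|n\langle x,x'\rangle|^{2j}=j!^2\,[y^j]\Big(1+\frac1m\sum_{l\ge1}\frac{y^l}{l!^2}\Big)^n\le j!^2\,w^{-j}e^{nw(1+w)/m}.$$
Take $D=\lfloor\alpha n/(4m)\rfloor$ and $w=jm/n\le\alpha/4$. The bounds $j!\le e\sqrt j\,(j/e)^j$ and $e^{\alpha/4}\le1+\alpha/2$ give (P2).

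## V. Conclusion

In large dimension, levels well below $d$ have asymptotically the same worst-case guarantee as a check of unitality. Level $O(d/\varepsilon^6)$ detects every unital channel whose recovery fidelity is below $64/(9\pi^2)-\varepsilon$. Any further constant improvement requires nearly $d^2$ levels.

Changing the relaxation does not remove this cost. For any fixed positive diamond-norm error below $2-128/(9\pi^2)\approx0.559$, Theorem 2 and Eq. (6) show that the smallest outer SDP approximation of the MU channels has size $\exp(d^{2+o(1)})$.

These limits are asymptotic and do not conflict with the good performance found for $d=3,4$ in Ref. [5]. We have not removed the logarithms in Eq. (5) or determined the limiting curves at $k\propto d$ and $k\propto d^2$.

## Appendix A: Proof of Lemma 1

Let $n=k+1$, and let $X$ be optimal in Eq. (3). Transpose all $k$ copies of $BC'$, identify each $C'B$ with $AB'$, and divide by $d^2$. This gives a state $Y$ on $n$ copies of $\mathbb C^d\otimes\mathbb C^d$.

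The objective becomes $\operatorname{tr}(Y\mathbb F)-1$, where $\mathbb F$ swaps the first two copies. Passing thus forces $\mathbb FY=Y$. By permutation invariance, $Y$ is supported on the fully symmetric subspace. Hence
$$\mathcal L\big(|K\rangle\!\rangle\langle\!\langle K|^{\otimes n}\big)=d^nY$$
defines a functional on polynomials of bidegree $(n,n)$ in $(K,\bar K)$. Positivity of $Y$ and of its transpose on one copy gives $\mathcal L(|p|^2)\ge0$ for $p$ of bidegree $(n,0)$ or $(n-1,1)$.

Put $q=\tau(K^\dagger K)$, $\Delta=KK^\dagger-q\mathbb 1$ and $\Delta'=K^\dagger K-q\mathbb 1$. The marginal constraint says
$$\mathcal L(q^{n-1}|K\rangle\!\rangle\langle\!\langle K|)=E,\qquad\mathcal L(q^{n-2}|K\rangle\!\rangle\langle\!\langle K|\otimes\Delta)=0.$$
In particular $\mathcal L(q^{n-2}\operatorname{tr}\Delta^2)=0$. The same holds for $\Delta'$, because $\operatorname{tr}\Delta'^2=\operatorname{tr}\Delta^2$.

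Expanding into squares gives $\mathcal L(|\mu h|^2)=0$ for every entry $h$ of $\Delta$ or $\Delta'$ and every holomorphic monomial $\mu$ of degree $n-2$. Every monomial $g$ of bidegree $(n-1,n-1)$ can be written as $\mu\bar p$ with $p$ of bidegree $(n-1,1)$. Cauchy–Schwarz then gives $\mathcal L(gh)=0$.

Consequently $\mathcal L(K^{\otimes n}\otimes\bar K^{\otimes n})$ commutes with $|\Phi^+\rangle\langle\Phi^+|$ acting on one factor $K$ and one factor $\bar K$. It also commutes with permutations within either group of factors. By mixed Schur–Weyl duality [17], these operators generate the commutant of $U^{\otimes n}\otimes\bar U^{\otimes n}$. The bicommutant theorem shows that $\mathcal L$ is a linear combination of evaluations at unitaries. It therefore depends only on the restriction of a polynomial to $U(d)$.

Extend $\mathcal L$ to lower degrees by averaging over the global phase and homogenizing with $q=1$. If $p$ is holomorphic with homogeneous parts $p_j$, then $\mathcal L(|p|^2)=\sum_j\mathcal L(q^{n-j}|p_j|^2)\ge0$. ∎

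## Appendix B: Proof of Lemma 2

Put $x=|U\rangle\!\rangle/\sqrt d$ and $w_g=|1+g^\dagger x|^2/2$. For a standard complex Gaussian vector $g$,
$$\mathbb E_gw_g=1,\qquad\mathbb E_g[w_gg^\dagger]=x^\dagger/2,\qquad\mathbb E_g[w_ggg^\dagger]=\mathbb 1+xx^\dagger/2.\tag{B1}$$

Let $W_j=w_{g_1}\cdots w_{g_j}$. Draw $g_1,\dots,g_k$ with density $\mathcal L(W_k)$ relative to the Gaussian measure. For $0\le j\le k$ define
$$\mathcal L_j=\frac{\mathcal L(W_j\,\cdot\,)}{\mathcal L(W_j)},\qquad m_j=\mathcal L_j(x),\qquad S_j=\mathcal L_j(xx^\dagger)-m_jm_j^\dagger.$$
By Lemma 1, $S_j\succeq0$, and $d\,\mathcal L_j(xx^\dagger)$ is the Choi matrix of a unital channel. Its average is $E$. The vectors $m_j$ form a martingale with $|m_j|\le1$.

Given the first $j<k$ vectors, $g=g_{j+1}$ has density $\mathcal L_j(w_g)$. Equation (B1) gives the conditional expectations
$$\mathbb E\langle S_jg,m_{j+1}-m_j\rangle=\tfrac12\operatorname{tr}S_j^2,\qquad\mathbb E|S_jg|^2\le\tfrac32\operatorname{tr}S_j^2.$$
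By Cauchy–Schwarz, $\mathbb E|m_{j+1}-m_j|^2\ge\operatorname{tr}S_j^2/6$.

The expected squared increments sum to at most one. Hence some $j<k$ has $\mathbb E\operatorname{tr}S_j^2\le6/k$. Take $|M\rangle\!\rangle=\sqrt d\,m_j$ and $\Sigma=dS_j$. ∎

## Appendix C: Proof of Lemma 3

Let $Y_f=M\otimes1+\sum_iA_i\otimes c_i$, where the $c_i$ are free standard circular elements with trace $\phi$. For $t>0$ define the positive definite matrices
$$R_1=(\mathrm{id}\otimes\phi)\frac t{t^2+Y_fY_f^\dagger},\qquad R_2=(\mathrm{id}\otimes\phi)\frac t{t^2+Y_f^\dagger Y_f}.$$
Traciality gives $\tau R_1=\tau R_2$.

**Comparison with the free model.** We use Theorem 2.8 of Ref. [18]. Consider a self-adjoint Gaussian matrix $H$ with arbitrary mean, and put $\sigma^2=\|\mathbb E(H-\mathbb EH)^2\|$. At the point $it$, its expected resolvent differs in norm from that of its free model by at most $C\sigma^2\|\mathrm{Cov}(H)\|\,t^{-5}$.

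For $H=\left(\begin{smallmatrix}0&Y\\Y^\dagger&0\end{smallmatrix}\right)$ we have $\sigma\le1$ and $\|\mathrm{Cov}(H)\|\le v$. Since $|y|=\frac2\pi\int_0^\infty\big(1-\frac{t^2}{t^2+y^2}\big)dt$, it follows that
$$\big|\mathbb E\tau|Y|-(\tau\otimes\phi)|Y_f|\big|\le\frac2\pi\int_0^\infty\min\{1,Cvt^{-4}\}\,dt\le Cv^{1/4}.$$
It remains to prove $(\tau\otimes\phi)|Y_f|\ge8/(3\pi)$.

**A determinant formula.** Put $\mathcal A(Z)=\sum_iA_iZA_i^\dagger$, $a=t+\mathcal A(R_2)$ and $b=t+\mathcal A^*(R_1)$. The Dyson equation for the free resolvent [19], together with Schur complements, gives
$$R_1=(a+Mb^{-1}M^\dagger)^{-1},\qquad R_2=(b+M^\dagger a^{-1}M)^{-1}.$$
The function $L(t)=(\tau\otimes\phi)\log(t^2+Y_fY_f^\dagger)$ satisfies
$$L=\frac1d\log\det\begin{pmatrix}a&-M\\M^\dagger&b\end{pmatrix}-\tau\big(R_1\mathcal A(R_2)\big).\tag{C1}$$
Indeed, the first term has derivative $\tau(R_1a'+R_2b')$, so both sides have derivative $\tau R_1+\tau R_2$. Both equal $2\log t+o(1)$ at infinity. Determinant formulas of this kind appear in Ref. [20].

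**The inequality.** Let $\Gamma=R_1^{1/2}Mb^{-1}M^\dagger R_1^{1/2}$. Then $\mathbb 1-\Gamma=R_1^{1/2}aR_1^{1/2}$, so $0\preceq\Gamma\prec\mathbb 1$. The determinant in Eq. (C1) equals $\det a/\det R_2$. Therefore
$$L=-\tau\log R_1-\tau\log R_2-1+t\,\tau R_2+\tau\big[\Gamma+\log(\mathbb 1-\Gamma)\big].\tag{C2}$$

By assumption, $\mathcal T(Z)=\mathcal A(Z)+MZM^\dagger$ is a unital channel. The Woodbury identity $R_2=b^{-1}-b^{-1}M^\dagger R_1Mb^{-1}$ gives
$$R_1^{1/2}\,\mathcal T(t+R_2)\,R_1^{1/2}=(\mathbb 1-\Gamma)+(\Gamma-\Gamma^2)=\mathbb 1-\Gamma^2.$$
By majorization, a unital channel cannot decrease the determinant of a positive matrix. Using also $\Gamma\succeq\log(\mathbb 1+\Gamma)$, we get
$$\tau\big[\Gamma+\log(\mathbb 1-\Gamma)\big]\ge\tau\log(\mathbb 1-\Gamma^2)\ge\tau\log R_1+\tau\log(t+R_2).$$
Substitution in Eq. (C2) yields
$$L(t)\ge\tau\big[\log(\mathbb 1+tR_2^{-1})+tR_2-\mathbb 1\big]\ge\min_{z>0}\big[\log(1+t/z)+tz-1\big].$$

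The minimizer solves $z(t+z)=1$. This is the Dyson equation of a single circular element $c_1$, for which every step above is an equality. Finally, $|y|=\frac1\pi\int_0^\infty\log(1+y^2/t^2)\,dt$ gives
$$(\tau\otimes\phi)|Y_f|\ge\phi|c_1|=\frac8{3\pi}.\qquad∎$$

## Appendix D: Positivity after smoothing

Let $y,w$ be independent standard Gaussian vectors in any finite dimension, and put $P_uA(y)=\mathbb E_wA(y+\sqrt u\,w)$. The $L^p$ norms of matrix functions refer to the Gaussian measure and the Hilbert–Schmidt norm.

**Lemma 4.** *Let $\lambda$ be a real linear functional of norm at most one on $L^2$ functions with Hermitian $r\times r$ values. Suppose that $\lambda(p^\dagger p)\ge0$ for all rectangular matrix polynomials $p$ of degree at most $D$, where $D\ge2$. Then, for $u>0$ and measurable $0\preceq A\preceq\mathbb 1$,*
$$\lambda(P_uA)\ge-Cr\exp(-cD/\log^2D),$$
*where $c,C$ depend only on $u$.*

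The decomposition in Step 2 and its iteration are due to Kothari and Lin [11], who work on the Boolean cube. We give a Gaussian version and combine it with an $L^4$ estimate in the spirit of Ref. [21].

**Step 1: polynomial approximation.** Fix $v>0$. We claim that there are $\theta<1$ and $C$, depending only on $v$, with the following property. If $\Psi$ is a Hilbert-space-valued function bounded by one, then $P_v\Psi$ lies within $C\theta^D$ in $L^4$ of a polynomial of degree at most $D$.

Let $T_z$ multiply the Hermite component of degree $j$ by $z^j$. It is a contraction on $L^2$ for $|z|\le1$, and on $L^\infty$ for $z\in[-1,1]$. With $z=\tanh\zeta$, these conditions hold for $|\operatorname{Im}\zeta|\le\pi/4$ and $\operatorname{Im}\zeta=0$, respectively. By Stein interpolation, $T_z$ is a contraction on $L^4$ for $|\operatorname{Im}\zeta|\le\pi/8$.

Put $\rho=(1+v)^{-1/2}$ and $\tilde\Psi(y)=\Psi(y/\rho)$, so that $P_v\Psi=T_\rho\tilde\Psi$. With $z(\xi)=\tanh(\frac12\operatorname{artanh}\xi)$, the map $\xi\mapsto T_{z(\xi)}\tilde\Psi$ is holomorphic on the unit disc and bounded by one in $L^4$. Its $j$th Taylor coefficient has norm at most one. That coefficient has degree at most $j$, because $z(0)=0$. Truncating the series at order $D$ and evaluating at $\xi=\theta=2\rho/(1+\rho^2)$ proves the claim.

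**Step 2: decomposition.** Let $R=A^{1/2}$, and stack all ordered derivatives vertically to form
$$R_j^v=\sqrt{v^j/j!}\;\nabla^jP_vR,\qquad Q_j^v=(R_j^v)^\dagger R_j^v.$$
Parseval's identity for Hermite polynomials, applied to $R$ and to $R_l^v$, gives
$$\sum_jQ_j^v=P_vA\preceq\mathbb 1,\qquad P_vQ_l^v=\sum_{j\ge l}\binom jl2^{-j}Q_j^{2v}.\tag{D1}$$

We have $R_j^{u/2}=2^{j/2}P_{u/4}R_j^{u/4}$, and $R_j^{u/4}$ is bounded by $\sqrt r$. By Step 1 and Hölder's inequality, $Q_j^{u/2}$ lies within $Cr2^j\theta^D$ in $L^2$ of some $p^\dagger p$ with $\deg p\le D$. The same holds for each translate of $Q_j^{u/2}$. Averaging over translates gives
$$\lambda(P_vQ_j^{u/2})\ge-Cr\,2^j\theta^D\qquad(v\ge0).\tag{D2}$$

Put $J_i=4i^22^i$. Let $I$ be the largest integer with $2^{J_I}\le\theta^{-D/2}$. Then $q=2^I\ge cD/\log^2D$. Set $v_i=2^iu/(2q)$ for $0\le i\le I$.

Start with $S_0=Q_0^{v_0}$ and $H_0=P_{v_0}A-S_0$. Since $H_0$ is a variance,
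$$0\preceq H_0\preceq P_{v_0}\big[(R-\tfrac12\mathbb 1)^2\big]\preceq\tfrac14\mathbb 1.$$
Suppose that $S_{i-1}=\sum_{j\le J_{i-1}}a_jQ_j^{v_{i-1}}$ with $a_j\in[0,1]$. By Eq. (D1), $P_{v_{i-1}}S_{i-1}=\sum_ja_j'Q_j^{v_i}$ with
$$0\le a_j'\le\Pr[\mathrm{Bin}(j,\tfrac12)\le J_{i-1}].$$
Let $S_i$ collect the terms with $j\le J_i$, and let $H_i$ collect the rest. For $j>J_i$, Hoeffding's inequality gives
$$a_j'\le\exp\Big(-\frac{(J_i-2J_{i-1})^2}{2J_i}\Big)\le e^{-2^{i+1}}.$$
Thus $0\preceq H_i\preceq e^{-2^{i+1}}\mathbb 1$ for $i\ge1$. By construction,
$$P_vA=P_{v-u/2}S_I+\sum_{i=0}^IP_{v-v_i}H_i\qquad(v\ge u/2).\tag{D3}$$

**Step 3: iteration.** For integers $n\ge0$, let $\beta_n$ be the supremum of $-\lambda(P_{nv_0}A)$ over all measurable $0\preceq A\preceq\mathbb 1$. Then $0\le\beta_n\le\sqrt r$. For $n\ge q$, Eqs. (D2) and (D3) give
$$\beta_n\le\tfrac14\beta_{n-1}+\sum_{i=1}^Ie^{-2^{i+1}}\beta_{n-2^i}+\epsilon_D,\qquad\epsilon_D=Cr\theta^{D/2}.$$
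The coefficients sum to less than $1/2$, and $e/4+\sum_{i\ge1}e^{-2^i}<1$. Induction therefore gives $\beta_n\le\sqrt r\,e^{q-n}+2\epsilon_D$. Taking $n=2q$ proves the lemma. ∎

## Appendix E: Proof of Theorem 2

Choose $\eta$ small in terms of $\varepsilon$, and take $\mathcal V\cong\mathbb C^N$ and $x$ from Sec. IV. We identify matrices with their vectors $|K\rangle\!\rangle$.

**A subspace far from all unitaries.** Let $s=\lfloor(1-\alpha)N\rfloor$ and $u=\alpha^2\eta^2/64$, with $\alpha$ chosen below. Call $G\in\mathbb C^{s\times N}$ *good* if its $s$ singular values lie in $[\alpha\sqrt N/4,\,3\sqrt N]$ and
$$\tau|K|\le(\sqrt\varphi+3\eta)\sqrt{\tau(K^\dagger K)}\qquad\text{for all }K\in\ker G.\tag{E1}$$

If $G$ is a standard complex Gaussian matrix, then $\sqrt{1+u}\,G$ is good with probability $1-e^{-\Omega(N)}$. For the singular values this is standard concentration [22]. For Eq. (E1), note that the kernel is uniformly distributed and that its unit sphere has an $\eta$-net of size at most $(3/\eta)^{2(N-s)}$. The function $\tau|K|$ is 1-Lipschitz in the norm $\sqrt{\tau(K^\dagger K)}$. By (P1) and Lévy's lemma, it exceeds $\sqrt\varphi+2\eta$ at any one net point with probability at most $e^{-c\eta^2N}$. A union bound applies once $\alpha=\alpha(\eta)$ is small enough.

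Let $\Pi$ project onto $\mathcal V$. The set
$$\mathcal K'=\{\Pi E\Pi/d':\mathcal E\in\mathcal K,\ \operatorname{tr}\Pi E=d'\}$$
consists of states on $\mathcal V$ and has a lift of size $r$. It contains every $xx^\dagger$, as the unitary $U\oplus\mathbb 1$ shows.

**Claim.** *There are a good $G$ and a state $J\in\mathcal K'$ with $\operatorname{tr}(G^\dagger GJ)<2uN$.*

We first deduce the theorem. Let $\Pi_0$ project onto $\ker G$. The singular value bound gives $\operatorname{tr}\Pi_0J\ge1-32u/\alpha^2$. For large $d$, a channel corresponding to $J$ therefore has $\operatorname{tr}\Pi_0E/d\ge1-\eta^2$.

Split each Kraus operator into its components in $\ker G$ and orthogonal to it. Equations (2) and (E1), with Minkowski's inequality, give $\sqrt F\le\sqrt\varphi+4\eta$.

For every unitary $V$ we have $|\tau(V^\dagger K)|\le\tau|K|$. Hence every MU channel satisfies $\operatorname{tr}\Pi_0E'/d\le(\sqrt\varphi+3\eta)^2$. Measuring $\Pi_0$ on the normalized Choi state gives the diamond-norm bound.

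**Factorization.** Suppose that the claim is false, and take $D$ from (P2). That property involves only finitely many moments of $x$. By Carathéodory's theorem, we may assume that $x$ has finite support.

For good $G$, the affine function $\operatorname{tr}(G^\dagger GJ)/N-2u$ is nonnegative on $\mathcal K'$. Conic duality [23] gives positive semidefinite matrices $A(G),B(x)$ of size at most $r+1$ with
$$H(G,x):=\mathbf 1_{\rm good}(G)\big(|Gx|^2/N-2u\big)=\operatorname{tr}A(G)B(x).$$
Choosing $A(G)$ of least norm makes it measurable and zero on bad $G$.

After compression and a change of basis, we may assume $\mathbb E_xB(x)=\mathbb 1$. Then $\operatorname{tr}A(G)\le9$. By Markov's inequality, the event $\Omega=\{\operatorname{tr}B(x)\le2(r+1)\}$ has probability at least $1/2$.

**Planting a unitary.** We use the complex, noiseless version of the negatively spiked Wishart model [24]. For standard Gaussian $G$, the matrix $G_x=G(\mathbb 1-xx^\dagger)$ has $x$ in its kernel. With $\ell_j$ the Laguerre polynomials, put
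$$L_x(G)=\sum_{j_1+\dots+j_s\le D}\ \prod_{i=1}^s\ell_{j_i}\big(|(Gx)_i|^2\big).$$

The series $\sum_jt^j\ell_j(|g|^2)$ is the density of a complex Gaussian of variance $1-t$ relative to the standard one. Its $j$th term has Hermite degree $2j$. Letting $t\to1$ gives
$$\mathbb E_G[L_x(G)p(G)]=\mathbb E_G\,p(G_x)\qquad(\deg p\le2D).\tag{E2}$$
Standard complex Gaussians with correlation $\varrho$ satisfy $\mathbb E\,\ell_j(|g|^2)\ell_l(|g'|^2)=\delta_{jl}|\varrho|^{2j}$. Hence
$$\mathbb E_G[L_xL_{x'}]=\sum_{j\le D}\binom{s+j-1}j|\langle x,x'\rangle|^{2j}\ge0.$$
By (P2) and $s+D\le(1-\alpha/2)N$, the average of this over $x,x'$ is at most
$$3\sum_{j\ge0}(j+1)(1-\alpha^2/4)^j=48/\alpha^4.$$

Define $\Lambda(h)=\mathbb E_{x,G}[\mathbf 1_\Omega(x)L_x(G)h(G,x)]$. Let $A'(G),B'(x)$ be any Hermitian matrix functions. Expanding the squared $L^2$ norm of $\mathbb E_x[\mathbf 1_\Omega L_xB'(x)]$ and using the last two displays gives
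$$|\Lambda(\operatorname{tr}A'B')|\le7\alpha^{-2}\,\|A'\|_{L^2}\,\sup_{x\in\Omega}\|B'(x)\|_{\rm HS}.\tag{E3}$$

**The contradiction.** By Eq. (E2), the functional $A'\mapsto\Lambda(\operatorname{tr}A'B)$ is nonnegative on $p^\dagger p$ whenever $\deg p\le D$. By Eq. (E3), its norm is at most $14(r+1)/\alpha^2$. Lemma 4, applied to $A/9$, gives
$$\Lambda(P_uH)\ge-C(r+1)^2\exp(-cD/\log^2D).\tag{E4}$$

We now evaluate the left side directly. Without the indicator in $H$, smoothing would give the polynomial $|Gx|^2/N+us/N-2u$. Its value at $G_x$ is at most $-u$. By Eq. (E2), it contributes at most $-u/2$.

The indicator subtracts $\operatorname{tr}[(P_uA')\,xx^\dagger]$, where $A'=\mathbf 1_{\rm bad}(G^\dagger G/N-2u\mathbb 1)$. Jensen's inequality and Cauchy–Schwarz give
$$\|P_uA'\|_{L^2}^2\le\mathbb E\|A'(\sqrt{1+u}\,G)\|_{\rm HS}^2\le e^{-\Omega(N)}.$$
Equation (E3) now shows that $\Lambda(P_uH)\le-u/2+o(1)$.

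Since $D=\Theta(d^\nu)$, this contradicts Eq. (E4) when the constant $c$ in Theorem 2 is small enough. This proves the claim and the theorem. ∎
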